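\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[margin=3.2cm]{geometry}
\usepackage[dvipsnames]{xcolor}
\usepackage[colorlinks=true,linkcolor=MidnightBlue,citecolor=MidnightBlue,urlcolor=MidnightBlue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title[Algebraically hyperbolic threefolds]{Algebraically hyperbolic threefolds are of general type}
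\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex projective threefold which is algebraically hyperbolic outside a proper closed subset is of general type, as the conjectures of Lang and Demailly predict. In particular, no Calabi--Yau threefold is algebraically hyperbolic, whatever its Picard number. The same holds for three-dimensional klt Campana orbifolds $(X,\Delta)$ with $K_X+\Delta\equiv0$.

On a Calabi--Yau threefold we construct a Zariski dense set of curves of unbounded degree whose genus is at most logarithmic in the degree. We reduce modulo a large prime $p$, take the Frobenius cover of a fixed curve, and attach rigid curves to it until the resulting stable map is isolated. This map lifts to characteristic zero. The rigid curves have genus $O(\log p)$ and come from configurations of linear sections that encode multiplication in a finite field.
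\end{abstract}
\maketitle
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{sec:intro}
Varieties are complex unless another field is named. Let $X$ be a projective variety and $H$ an ample Cartier divisor on $X$. In the notation $f:C\to X$, the curve $C$ is smooth, connected and projective, and $f$ is nonconstant.

\subsection{Result}\label{sec:result}
Following Demailly \cite{Dem}, one calls $X$ \emph{algebraically hyperbolic} if there is an $\varepsilon>0$ with
\begin{equation}\label{eq:hyperbolic}
2g(C)-2\ge\varepsilon\deg f^*H
\end{equation}
for all $f:C\to X$. If this is required only for curves not contained in some proper closed subset, $X$ is \emph{pseudo-algebraically hyperbolic}. The conjectures of Lang and Demailly predict that such a variety is of general type, see \cite{Lang,Dem,JK,Jav}.

We will violate \eqref{eq:hyperbolic} by a wide margin. Say that an open subset $U\subset X$ has \emph{dense curves of logarithmic genus} if there is a constant $c$ with the following property. For every proper closed subset $Z\subset X$ and every $d_0$, there is an $f:C\to U$ with
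\begin{equation}\label{eq:loggenus}
f(C)\not\subset Z,\qquad \deg f^*H\ge d_0,\qquad g(C)\le c\log\deg f^*H .
\end{equation}
The choice of $H$ affects only $c$. Our main theorem is the following.

\begin{theorem}\label{thm:main_gen}
A smooth projective threefold that is not of general type has dense curves of logarithmic genus. Consequently,
\begin{itemize}
\item a pseudo-algebraically hyperbolic threefold is of general type;
\item an algebraically hyperbolic smooth projective threefold has ample canonical bundle.
\end{itemize}
\end{theorem}

The essential case is that of trivial canonical class, which we treat for Campana orbifolds. Suppose that $X$ is normal, and let
\[
\Delta=\sum_{i=1}^s\left(1-\frac1{m_i}\right)D_i
\]
with distinct prime divisors $D_i$ and integers $m_i\ge2$. The case $s=0$ is included. As in \cite{CT}, the \emph{basic open} $X^\circ$ is the locus where both $X$ and $\sum D_i$ are smooth.

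\begin{theorem}\label{thm:orbifold}
Suppose that $(X,\Delta)$ is a projective klt pair of dimension three with $K_X+\Delta\equiv0$. Then $X^\circ$ has dense curves of logarithmic genus. They can be taken to be Campana curves: every contact order with $D_i$ is divisible by $m_i$.
\end{theorem}

Campana's program \cite{Cam} divides orbifolds according to the sign of $K_X+\Delta$ and predicts the behavior of curves in each class. Chen and Tseng \cite{CT} proved that $(X,\Delta)$ is Campana rationally connected when $-(K_X+\Delta)$ is nef and big. Theorem~\ref{thm:orbifold} concerns the next class. Their proof starts from a curve of negative canonical degree, as do bend-and-break \cite{Mori} and the jet method of \cite{DGG}. When $K_X+\Delta\equiv0$ there is no such curve.

It is classical that Theorem~\ref{thm:main_gen} reduces to Calabi--Yau threefolds; compare \cite{Pet}. Rational curves on these have been found under additional hypotheses, such as Picard number greater than $13$ \cite{HW}, or Picard number greater than $4$ together with a nonzero nef divisor that is not ample \cite{DF}. Curves of bounded genus and unbounded degree on general Calabi--Yau complete intersections are constructed in \cite{Knu}. For algebraic non-hyperbolicity of hyperk\"ahler manifolds, see \cite{KV}. We know of no earlier result of this kind that applies to an arbitrary Calabi--Yau threefold of Picard number one.

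The preprint \cite{OAI} proves that compact Kobayashi hyperbolic K\"ahler manifolds have ample canonical bundle. Kobayashi hyperbolicity implies algebraic hyperbolicity \cite{Dem}, while the converse is an open conjecture. For projective threefolds, Theorem~\ref{thm:main_gen} is therefore the stronger statement. Our proof is algebraic and does not use \cite{OAI}.

We do not produce rational curves, and our bound on the genus is not uniform in the degree. In dimension $n>3$, we obtain the conclusion of Theorem~\ref{thm:main_gen} only when $n-3\le\kappa(X)<n$, see Theorem~\ref{thm:kodaira}.

Part~\ref{part:gorenstein} contains the construction on Gorenstein Calabi--Yau threefolds. Part~\ref{part:general} deduces the two theorems above from it.

\subsection{Acknowledgment}
Several ingredients are borrowed. Raising the degree by Frobenius at fixed genus is Mori's idea \cite{Mori}. Lifting reducible stable maps by a dimension count, and attaching rigid curves to make this possible, are the methods of Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL} for K3 surfaces. The description of node smoothings by poles of normal fields is as in \cite{GHS}. Encoding arithmetic by incidences goes back to von Staudt and underlies the universality theorems of Mn\"ev and Vakil \cite{Vak}. The configurations that we use are parts of Dowling geometries \cite{Dow}.

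\part{Gorenstein case}\label{part:gorenstein}

\section{Overview: Gorenstein case}
This part proves the following statement, in which the curves are not multiple covers.

\begin{theorem}\label{thm:main}
Let $Y$ be a normal projective threefold with canonical singularities, $K_Y\sim0$ and $H^1(Y,\OO_Y)=0$. Let $Y^\circ\subset Y_{\mathrm{reg}}$ be open with complement of codimension at least $2$ in $Y$, and let $H$ be ample. There is a constant $c$ such that, for every $d_0$, the complete integral curves $D\subset Y^\circ$ with
\[
H\cdot D\ge d_0,\qquad g(D)\le c\log(H\cdot D)
\]
have Zariski dense union. Here $g(D)$ is the geometric genus.
\end{theorem}

\subsection{Proof strategy}
Stable maps to $Y^\circ$ have expected dimension zero in every genus and degree. An isolated stable map in characteristic $p$ therefore lifts to characteristic zero, even if it is a nonreduced point of its moduli space (Lemma~\ref{lem:lifting}).

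Fix a general linear section $C\subset Y$ of dimension one, reduce modulo $p$, and let $F:B\to C$ be the Frobenius morphism. The map $B\to Y$ has fixed genus and degree proportional to $p$. It is not isolated, since $C$ moves, and it may also deform to separable maps. Both kinds of deformation are controlled by the sheaf
\[
\cN=F_*F^*(T_Y|_C)/T_C .
\]
Its two cohomology groups have the same dimension $\nu$, which is bounded independently of $p$ (Lemma~\ref{lem:sheaf}).

We form a comb with handle $B$ and rigid teeth. A tooth imposes one condition on $H^0(\cN)$, because the handle must continue to meet it. It also brings one smoothing parameter, with an obstruction in $H^1(\cN)$. If $\nu$ teeth give independent conditions and independent obstructions, the comb is isolated (Proposition~\ref{prop:isolated}). The normal component of a section of $\cN$ may have $O(p)$ zeros. We thus need to choose the points of attachment from a larger set, while keeping the genus of the teeth much smaller than $p$.

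Proposition~\ref{prop:teeth} supplies rigid curves of genus $O(\log Q)$ through each $\FF_Q$-point of a fixed dense open subset of $Y$. A line in the projective space of hyperplane sections defines a curve on $Y$, and two lines that meet define curves that meet. Through Menelaus' theorem, a configuration of lines can record a relation $w=u_1u_2$ among scalars. Every $u\in\FF_Q^*$ satisfies the separable equation $u^{Q-1}=1$, and checking it takes $O(\log Q)$ multiplications. This gives configurations of $O(\log Q)$ curves with no infinitesimal motion. The residue theorem then shows that gluing them along a suitable subset of their intersections gives a rigid stable map (Lemmas~\ref{lem:gluing} and~\ref{lem:framework}).

\section{Preparation on stable maps}\label{sec:prep}
Let $k$ be an algebraically closed field and $Y^\circ$ a smooth quasi-projective threefold over $k$ with a nowhere vanishing $3$-form $\Omega$. The domains of our stable maps are stable curves of genus at least $2$. A stable map to $Y^\circ$ is \emph{rigid} if its first-order deformations are trivial. All its deformations over local Artin $k$-algebras are then trivial. It is \emph{isolated} if its formal deformations over $k[[t]]$ are trivial.

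\subsection{Lifting an isolated map}
\begin{lemma}\label{lem:lifting}
Let $R$ be a domain that is smooth over $\mathbb Z$, and let $\cY^\circ\to\Spec R$ be smooth and quasi-projective of relative dimension $3$, with trivial relative canonical bundle. Let $\varphi$ be an isolated stable map to the geometric fiber at a maximal ideal $\mathfrak m$. Then $\varphi$ is a specialization of a stable map defined over a finite extension of the fraction field of $R$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the domain and $g$ its arithmetic genus. Take an integral \'etale chart $\mathcal U$ of $\overline{\mathcal M}_g\times\Spec R$ at $\Gamma$, with universal curve $\mathcal C$. By \cite[Theorem~II.1.7]{Kol}, the dimension of $\Hom_{\mathcal U}(\mathcal C,\cY^\circ_{\mathcal U})$ at the closed point $[\varphi]$ is at least
\[
\chi(\varphi^*T_{Y^\circ})+\dim\mathcal U=3(1-g)+(3g-3)+\dim R=\dim R .
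\]
Since $\varphi$ is isolated, a neighborhood of $[\varphi]$ is quasi-finite over $\Spec R$. A component through $[\varphi]$ therefore dominates $\Spec R$ and is generically finite over it.
\end{proof}

\subsection{Smoothing a node}\label{sec:node}
Put $A'=k[t]/(t^{m+1})$, $\epsilon=t^m$ and $A=A'/(\epsilon)$, where $m\ge1$. Consider a deformation of a nodal curve over $A'$ whose restriction to $A$ has completed local ring $A[[x,x']]/(xx')$ at a given node. We can lift $x,x'$ so that the completed local ring over $A'$ is
\begin{equation}\label{eq:node}
A'[[x,x']]/(xx'-\tau\epsilon),\qquad \tau\in k .
\end{equation}
On the punctured first branch we have $x'=\tau\epsilon/x$, and functions have expansions in $A'((x))$. Declaring the functions with expansion in $A'[[x]]$ to be regular fills in the puncture. We do the same on the second branch. The result is a deformation over $A'$ of the curve normalized at this node, with marked sections $x=0$ and $x'=0$. If $\tau=0$, gluing the two sections recovers the given deformation.

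Now let $\Gamma$ be a disjoint union of stable curves with smooth components $\Gamma_\alpha$, and let $\gamma:\Gamma\to Y^\circ$ be unramified. Write $N_\alpha$ for the normal bundle of $\gamma|_{\Gamma_\alpha}$. At a node $j$ joining $\Gamma_\alpha$ and $\Gamma_\beta$, the branches have linearly independent tangent vectors $v,v'$ in $T_{Y^\circ}$. For $s=(s_\alpha)\in\bigoplus_\alpha H^0(N_\alpha)$, put
\begin{equation}\label{eq:h}
h_j(s)=\Omega\bigl(v,v',s_\alpha(j)-s_\beta(j)\bigr).
\end{equation}
This vanishes exactly when the branches still meet to first order after being moved by $s$.

\begin{lemma}\label{lem:gluing}
If the $h_j$ form a basis of the dual of $\bigoplus_\alpha H^0(N_\alpha)$, then $\gamma$ is rigid on each connected component of $\Gamma$.
\end{lemma}

\begin{proof}
A first-order deformation of $\gamma$ determines sections $\sigma_\alpha$ of $N_\alpha$ away from the nodes. At the node $j$, use \eqref{eq:node} and formal coordinates on $Y^\circ$. The deformed map is $a(x)+a'(x')+\epsilon u(x,x')$, where $a(x)=vx+\cdots$ and $a'(x')=v'x'+\cdots$. Restriction to the punctured branches gives
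\[
\sigma_\alpha=\frac{\tau_jv'}{x}+u(0,0)+O(x),\qquad
\sigma_\beta=\frac{\tau_jv}{x'}+u(0,0)+O(x').
\]
For any $s$, the rational $1$-forms $\Omega(d\gamma,\sigma_\alpha,s_\alpha)$ have poles only at the nodes. The two residues at $j$ add up to $\tau_jh_j(s)$. The residue theorem gives $\sum_j\tau_jh_j=0$, so all $\tau_j$ vanish.

The $\sigma_\alpha$ are now regular, and the displayed formulas give $h_j(\sigma)=0$ for all $j$. Hence $\sigma=0$, and the deformation of each $\gamma|_{\Gamma_\alpha}$ is trivial. The nodes cannot slide along the components, because $v$ and $v'$ are independent.
\end{proof}

\section{Rigid curves through a point over a finite field}\label{sec:rigid}
Let $Y$ be an integral projective threefold over $k$ containing $Y^\circ$ as an open subset. Let $L$ be very ample, put $V=H^0(Y,L)$ and $d=L^3$, and assume that
\begin{equation}\label{eq:vanishing}
\begin{gathered}
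\dim V=n+1\ge11,\qquad H^1(\OO_Y)=0,\\
H^i(L^{-j})=0\quad\text{for } i\le2,\ j=1,2.
\end{gathered}
\end{equation}
In the situation of Theorem~\ref{thm:main}, the variety $Y$ is Cohen--Macaulay, so all large multiples of $H$ have these properties.

\subsection{Frameworks of linear sections}
By \emph{points}, \emph{lines} and \emph{planes} of $V$ we mean subspaces of dimension $1$, $2$ and $3$. A line or plane is \emph{transverse} if its zero scheme in $Y$ lies in $Y^\circ$ and is smooth of codimension $2$ or $3$, respectively.

Let $C_\ell$ be the zero scheme of a transverse line $\ell$, with normal bundle $N_\ell$. The Koszul complex and \eqref{eq:vanishing} show that $C_\ell$ is connected and that $H^0(C_\ell,L)=V/\ell$. Thus
\begin{equation}\label{eq:normal}
N_\ell=\ell^*\otimes L|_{C_\ell},\qquad H^0(N_\ell)=\Hom(\ell,V/\ell).
\end{equation}
By adjunction, $C_\ell$ has genus $g=d+1$. In particular, $L|_{C_\ell}$ has degree $g-1$.

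A \emph{framework} is a finite set $\cF$ of transverse lines. A \emph{crossing} of $\cF$ consists of $\ell,\ell'\in\cF$ and a point $y\in C_\ell\cap C_{\ell'}$ at which the tangent lines are distinct. At a crossing, there are $a\in\ell$ and $a'\in\ell'$, unique up to a common scalar, with $d_ya=d_ya'\ne0$. This covector annihilates both tangent lines. The vanishing of \eqref{eq:h} at the crossing therefore reads
\begin{equation}\label{eq:crossing}
s_\ell(a)(y)=s_{\ell'}(a')(y).
\end{equation}
A \emph{motion} of $\cF$ is a collection of maps $s_\ell\in\Hom(\ell,V/\ell)$ that satisfies \eqref{eq:crossing} at every crossing. The framework is \emph{rigid} if its only motion is zero.

Many curves of a framework may pass through one point. We use \'etale covers to separate the corresponding nodes.

\begin{lemma}\label{lem:cover}
Let $\ell$ be transverse, and let $r>3^{g-1}g!$ be a prime different from the characteristic. There is a connected \'etale cover $\pi:\widetilde C\to C_\ell$ of degree $r$ with $H^0(\pi^*N_\ell)=H^0(N_\ell)$.
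\end{lemma}

\begin{proof}
In the Jacobian of $C_\ell$, the locus $\Theta=\{M:H^0(L\otimes M)\ne0\}$ is a theta divisor. Choose $g-1$ members of the very ample system $|3\Theta|$ that contain the origin and have finite common intersection with $[r](\Theta)$. Pulling them back by $[r]$ shows that $\Theta$ contains at most
\[
\Theta\cdot(3r^2\Theta)^{g-1}=3^{g-1}g!\,r^{2g-2}
\]
points of order $r$. There are more than $r^{2g-1}$ subgroups of order $r$. One of them, generated by $M$ say, has no nonzero element in $\Theta$. The associated cover has $\pi_*\OO=\bigoplus_{i=0}^{r-1}M^i$, and the assertion follows from \eqref{eq:normal}.
\end{proof}

A \emph{tooth} at $y\in Y^\circ$ is a rigid unramified stable map to $Y^\circ$ together with a smooth point of its domain that maps to $y$. Its \emph{direction} is the image of the tangent line at that point, and its \emph{genus} is the arithmetic genus of the domain.

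\begin{lemma}\label{lem:framework}
Let $\cF$ be a rigid framework, $\ell_0\in\cF$ and $y\in C_{\ell_0}$. There is a tooth at $y$ with direction $T_yC_{\ell_0}$ and genus at most $c_1|\cF|$, where $c_1$ depends only on $n$ and $g$.
\end{lemma}

\begin{proof}
The functionals \eqref{eq:h} of the crossings span the dual of $\bigoplus_\ell H^0(N_\ell)$. Choose a set $J$ of crossings that gives a basis. Then $|J|=2(n-1)|\cF|$. Let $m_\ell$ be the number of members of $J$ that involve $\ell$. By Bertrand's postulate, there is a prime $r_\ell$ different from the characteristic with
\[
m_\ell+3^{g-1}g!<r_\ell\le4(m_\ell+3^{g-1}g!).
\]
Take covers $\widetilde C_\ell$ of these degrees from Lemma~\ref{lem:cover}. For each crossing in $J$, glue the two covers at a pair of points over it. As $r_\ell>m_\ell$, we can do so without using a point twice, and leave a point of $\widetilde C_{\ell_0}$ over $y$ unused.

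The resulting nodal curve satisfies the hypothesis of Lemma~\ref{lem:gluing}. Its connected component containing $\widetilde C_{\ell_0}$ is the required tooth. The genus is at most $g\sum r_\ell+|J|$, and $\sum m_\ell=2|J|$.
\end{proof}

\subsection{Multiplication by incidences}
Fix a basis $e_0,\ldots,e_n$ of $V$. For a finite set $S\subset k^*$ containing $1$, let $\cP(S)$ be the set of points of $V$ represented by
\[
e_i,\qquad e_i-ue_j\qquad(i\ne j,\ u\in S).
\]
We call $S$ \emph{admissible} if all lines and planes spanned by points of $\cP(S)$ are transverse. The lines then form a framework $\cF(S)$. Admissibility passes to subsets containing $1$.

\begin{lemma}\label{lem:menelaus}
Let $S_1,\ldots,S_m$ be admissible, and let $s$ be a motion of $\cF=\bigcup_q\cF(S_q)$. There are $\xi\in\End(V)$ and a function $\lambda:\bigcup_qS_q\to k$ such that
\begin{enumerate}
\item $\lambda(uw)=\lambda(u)+\lambda(w)$ whenever $u,w,uw$ belong to the same $S_q$;
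\item if $\lambda=0$, then $s_\ell(a)\equiv\xi(a)\pmod\ell$ for all $\ell\in\cF$ and $a\in\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Velocities of points.}
Let $a$ represent a point of $\cP(S_q)$, and let $\ell=\langle a,b\rangle$ and $\ell'=\langle a,b'\rangle$ be distinct lines of $\cF(S_q)$. The plane $\ell+\ell'$ is transverse. So $b'$ cuts out a reduced divisor on $C_\ell$, and each point of this divisor is a crossing. By \eqref{eq:crossing}, the section $s_\ell(a)-s_{\ell'}(a)$ vanishes on the divisor. It is therefore a constant multiple of $b'$ on $C_\ell$, and so lies in $\ell+\ell'$.

View the cosets $s_\ell(a)$, for $a\in\ell\in\cF(S_q)$, as affine lines in $V/ka$. We have shown that any two of them meet. Their directions are distinct and span $V/ka$, so they are not coplanar. Hence they have a unique common point $\dot a\in V/ka$, the \emph{velocity} of $a$. It is determined by the lines $\langle a,e_i\rangle$ and so does not depend on $q$. Conversely, the velocities determine $s$.

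\smallskip\noindent\emph{Normalization.}
For $\xi\in\End(V)$, subtracting $\xi$ from all $s_\ell$ and from all velocities preserves the relations
\begin{equation}\label{eq:velocity}
s_\ell(a)\equiv\dot a\pmod\ell ,
\end{equation}
which are all that we use from now on. We may thus arrange that $\dot e_i=0$ for all $i$. Then $s_\ell=0$ on the coordinate lines, so the velocity of $e_i-ue_j$ can be written as $-u\lambda_{ij}(u)e_j$ with $\lambda_{ij}(u)\in k$. The diagonal endomorphism with entries $\mu_i$ has $\lambda_{ij}=\mu_j-\mu_i$. We may therefore also arrange that $\lambda_{0j}(1)=0$ for $j\ge1$.

\smallskip\noindent\emph{The Menelaus relation.}
Let $i,j,l$ be distinct and $u,w,uw\in S_q$. The three points in the identity
\[
e_i-uwe_l=(e_i-ue_j)+u(e_j-we_l)
\]
lie on a line $\ell\in\cF(S_q)$. Apply $s_\ell$ and use \eqref{eq:velocity}. Since $e_j\equiv we_l\not\equiv0\pmod\ell$, we obtain
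\[
\lambda_{il}(uw)=\lambda_{ij}(u)+\lambda_{jl}(w).
\]
Taking $u=w=1$ shows that all $\lambda_{ij}(1)$ vanish. Taking one of $u,w$ equal to $1$ then shows that $\lambda_{ij}$ does not depend on $(i,j)$. This common function $\lambda$ satisfies (1). If it is zero, all normalized velocities vanish, which gives (2).
\end{proof}

\subsection{Choosing the basis and the model}\label{sec:model}
Given a nonzero polynomial $G(u,w)$, call $u_0\in k^*$ \emph{exceptional} if $u_0=1$, or if one of the polynomials $G(u_0,w)$ and $G(u,u_0)$ is identically zero. If $\deg G\le\delta$, there are at most $2\delta+1$ exceptional scalars.

For $y\in Y^\circ$ at which no $e_i$ vanishes, put
\[
u_j(y)=\frac{e_j(y)}{e_0(y)},\qquad S_y=\{1,u_1(y),\ldots,u_n(y)\},\qquad P_j=e_j-u_j(y)e_0 .
\]
The $P_j$ belong to $\cP(S_y)$ and form a basis of the space $V_y$ of sections vanishing at $y$.

\begin{lemma}\label{lem:basis}
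Let $Y$ and $Y^\circ$ be as in Theorem~\ref{thm:main}, and let $L$ satisfy \eqref{eq:vanishing}. For a general basis of $V$, there are a nonzero polynomial $G$, a dense open subset $U\subset Y^\circ$ on which no $e_i$ vanishes, and a finite set $\Lambda\subset U$ with the following properties.
\begin{enumerate}
\item If $u,w$ are nonzero scalars with $G(u,w)\ne0$, then $\{1,u,w,uw,u^2\}$ is admissible.
\item For $y\in U$, the set $S_y$ is admissible and no $u_j(y)$ is exceptional.
\item For $y\in U$, any three of the $d_yP_j$ are independent, and no three of the five tangent lines $\ker d_yP_{2i-1}\cap\ker d_yP_{2i}$, $1\le i\le5$, are coplanar.
\item An endomorphism $\xi$ of $V$ is scalar if $\xi(a)(y)=0$ for all $y\in\Lambda$ and all $a\in V_y$ with $d_ya=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility is a constructible condition on the basis and the scalars. By Bertini, general lines and planes are transverse. Since $\operatorname{GL}(V)$ is transitive on lines and on planes, any fixed $S$ is admissible for a general basis. The condition in (1) thus holds on a dense open set of triples consisting of a basis, $u$ and $w$. This gives $G$ for a general basis.

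Next fix $y\in Y^\circ$ and nonzero values for all $e_i(y)$. The bases with these values form one orbit of the stabilizer of the evaluation $V\to L|_y$. In each dimension, this group is transitive on the subspaces contained in $V_y$ and on those not contained in $V_y$. General lines and planes of both kinds are transverse. For the first kind, this holds because $V_y$ has $y$ as its only base point and separates tangent directions there. Hence $S_y$ is admissible for a general basis in the orbit. Also $(P_j)$ is then a general basis of $V_y$, so (3) holds at $y$.

These conditions therefore hold on a dense open set of pairs consisting of a basis and a point. For a general basis we obtain $U$. The functions $u_j$ are nonconstant, so we can shrink $U$ to avoid their exceptional values.

Suppose that the condition in (4) holds at every $y\in U$. It says that the vector field defined by $\xi$ on the ambient projective space is tangent to $Y$. The group of projective automorphisms of $Y$ is finite. Otherwise it would contain $\mathbb G_a$ or $\mathbb G_m$, and $Y$ would be uniruled, which is impossible for a canonical variety with $K_Y\sim0$. So $\xi$ is scalar. The conditions are linear in $\xi$, and finitely many points already impose all of them.
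\end{proof}

Choose a finitely generated ring $R\subset\CC$ and a projective model $\cY$ of $Y$ over $R$, on which $Y^\circ$, $\Omega$, $L$, the basis, $G$, $U$ and the points of $\Lambda$ are defined. All the conditions above are constructible. After inverting an element of $R$, we may assume that $R$ is smooth over $\mathbb Z$, that $\cY^\circ$ is smooth over $R$ with $\Omega$ nowhere vanishing, and that the following holds on every geometric fiber: the fiber is integral, $L$ is very ample, the $e_i$ are a basis, $G$ is nonzero, and \eqref{eq:vanishing} and (1)--(4) are satisfied. We use the same letters for these objects on a fiber.

\subsection{Teeth of logarithmic genus}
\begin{proposition}\label{prop:teeth}
There are constants $c_2$ and $p_0$ with the following property. Let $\mathfrak m\subset R$ be a maximal ideal of residue characteristic $p\ge p_0$. Let $\FF_Q$ be a finite extension of $R/\mathfrak m$ with algebraic closure $k$. At every $y\in U(\FF_Q)$ there are five teeth over $k$, of genus at most $c_2\log Q$, no three of whose directions are coplanar.
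\end{proposition}

\begin{proof}
We will construct $O(\log Q)$ admissible sets of bounded size, including $S_y$, such that the union $\cF$ of their frameworks is rigid. Lemma~\ref{lem:framework}, applied to the five lines $\langle P_{2i-1},P_{2i}\rangle$, then proves the proposition. Below, $\lambda$ is any function that satisfies Lemma~\ref{lem:menelaus}(1) for the sets being chosen. Put $\delta=\deg G$.

\smallskip\noindent\emph{A supply of fixed scalars.}
Consider the first $2\delta+1$ primes greater than $4\delta+2$, and choose $p_0$ larger than $2^r$ for each of these primes $r$. The sets $\mu_r\setminus\{1\}\subset k^*$ are pairwise disjoint, so one of them contains no exceptional scalar. Fix such an $r$. For $\zeta\in\mu_r\setminus\{1\}$, the set $\{1,\zeta,\zeta^2\}$ is admissible by Lemma~\ref{lem:basis}(1). Include all these sets. Then $\lambda(\zeta^2)=2\lambda(\zeta)$, and $r-1$ iterations give $(2^{r-1}-1)\lambda(\zeta)=0$. Hence $\lambda$ vanishes on $\mu_r$.

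\smallskip\noindent\emph{One multiplication.}
Let $u,w\in k^*$ be nonexceptional, possibly equal. We want $\zeta\in\mu_r\setminus\{1\}$ such that
\[
G(u,\zeta)\ne0,\qquad G(u\zeta,w)\ne0,\qquad uw\zeta\text{ is not exceptional}.
\]
These conditions exclude at most $4\delta+1<r-1$ values, so $\zeta$ exists. The sets $\{1,u,\zeta,u\zeta\}$ and $\{1,u\zeta,w,uw\zeta\}$ are admissible. Including them forces
\[
\lambda(u\zeta)=\lambda(u),\qquad \lambda(uw\zeta)=\lambda(u)+\lambda(w).
\]

\smallskip\noindent\emph{Fixing an element of the finite field.}
Let $u\in\FF_Q^*$ be nonexceptional. The binary expansion of $Q-1$ leads from $1$ to $Q-1$ in at most $2\log_2Q$ steps of the form $m\mapsto2m$ or $m\mapsto m+1$. Perform the multiplication above at each step. For each $m$ in this chain, we obtain a nonexceptional $w_m\in u^m\mu_r$ with $\lambda(w_m)=m\lambda(u)$. As $w_{Q-1}\in\mu_r$ and $Q-1\ne0$ in $k$, it follows that $\lambda(u)=0$. Then $\lambda$ also vanishes on every scalar introduced along the way.

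\smallskip\noindent\emph{Fixing the basis.}
Include the sets $S_z$ for $z\in\Lambda\cup\{y\}$, and apply the preceding step to each $u_j(z)\in\FF_Q^*$. This completes the construction, with $O(\log Q)$ sets. We now have $\lambda=0$, so by Lemma~\ref{lem:menelaus} every motion of $\cF$ is induced by some $\xi\in\End(V)$.

Let $z\in\Lambda$, with its sections $P_j$. For $4\le j\le n$, the lines $\langle P_1,P_2\rangle$ and $\langle P_3,P_j\rangle$ have a crossing at $z$, by Lemma~\ref{lem:basis}(3). With $a,a'$ as in \eqref{eq:crossing}, the section $a_j=a-a'$ satisfies
\[
d_za_j=0,\qquad \xi(a_j)(z)=0 .
\]
The coefficient of $P_j$ in $a_j$ is nonzero, because $d_zP_1,d_zP_2,d_zP_3$ are independent. So $a_4,\ldots,a_n$ form a basis of the kernel of $d_z$ on $V_z$. By Lemma~\ref{lem:basis}(4), $\xi$ is scalar, and the motion is zero.
\end{proof}

\section{Isolating a Frobenius cover}\label{sec:frobenius}
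Let $k$ have characteristic $p>0$, and let $Y^\circ$ be as in Section~\ref{sec:prep}. Let $C\subset Y^\circ$ be a smooth connected projective curve of genus $g\ge2$ with normal bundle $N$. The bundle $E=T_{Y^\circ}|_C$ has degree zero. We assume that it is semistable. Write $C=B^{(p)}$, and let $F:B\to C$ be the relative Frobenius morphism.

\subsection{The sheaf that controls deformations}
Using the inclusions $T_C\subset E\subset F_*F^*E$, define
\[
\cN=F_*F^*E/T_C .
\]
The projection $\cN\to F_*F^*N$ assigns to each $s\in H^0(\cN)$ a \emph{normal component} $s^\perp\in H^0(B,F^*N)$. Serre duality identifies $H^1(\cN)^*$ with the space of sections
\[
\eta\in H^0(B,K_B\otimes F^*E^*)
\]
that annihilate the image of $H^1(T_C)$ in $H^1(F^*E)$.

\begin{lemma}\label{lem:sheaf}
The following statements hold.
\begin{enumerate}
\item A nonzero section of $K_B\otimes F^*E^*$ has at most $4g-4$ zeros.
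\item The spaces $H^0(\cN)$ and $H^1(\cN)$ have the same dimension $\nu\le12g$.
\item If $s\in H^0(\cN)$ is nonzero, then $s^\perp\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the usual estimate for the instability of a Frobenius pullback, compare \cite{SB}. A section with $z$ zeros determines a line subbundle $W_1\subset F^*E^*$ of degree $z-(2g-2)$. Put $W_0=0$, and let $W_{i+1}$ be the subbundle generated by $W_i$ and its derivatives under the canonical connection. The rank grows by at most one at each step. Whenever it grows, the connection induces a nonzero linear map $W_i/W_{i-1}\to(W_{i+1}/W_i)\otimes K_B$. Thus $\deg W_i/W_{i-1}\ge z-i(2g-2)$ until the sequence stabilizes, at some rank $\rho\le3$.

By Cartier descent, $W_\rho$ is the pullback of a subbundle of $E^*$. Semistability gives
\[
0\ge\deg W_\rho\ge\rho z-\rho(\rho+1)(g-1),
\]
which proves (1).

We have $\chi(\cN)=3(1-g)-\chi(T_C)=0$. By (1), sections of $K_B\otimes F^*E^*$ are determined by their values at $4g-3$ points. This proves (2).

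The kernel of $\cN\to F_*F^*N$ is $T_C\otimes(F_*\OO_B/\OO_C)$. Differentiation embeds it in $F_*(K_B\otimes F^*T_C)$. This sheaf has no nonzero sections, since $(1-p)(2g-2)<0$. This proves (3).
\end{proof}

\subsection{A criterion for an isolated comb}
Take distinct points $y_1,\ldots,y_\nu\in C$, and let $b_i\in B$ lie over $y_i$. Let $\gamma_i:\Gamma_i\to Y^\circ$ be a tooth at $y_i$, with direction spanned by $v_i\notin T_{y_i}C$. Attaching $\Gamma_i$ to $B$ at $b_i$ gives a stable map
\[
\varphi:B\cup\Gamma_1\cup\cdots\cup\Gamma_\nu\longrightarrow Y^\circ
\]
that restricts to $F$ on $B$.

\begin{proposition}\label{prop:isolated}
The map $\varphi$ is isolated if the following two conditions hold.
\begin{enumerate}
\item[(a)] The only $s\in H^0(\cN)$ with $s^\perp(b_i)\in kv_i\subset N|_{y_i}$ for all $i$ is $s=0$.
\item[(b)] The $\nu$ functionals $\eta\mapsto\eta(b_i)(v_i)$ on $H^1(\cN)^*$ are independent.
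\end{enumerate}
\end{proposition}

\begin{proof}
Call a deformation of $\varphi$ over $A=k[t]/(t^m)$ \emph{standard} if it has the following form. Its domain is obtained by attaching the constant pointed curves $\Gamma_i\times\Spec A$ to a deformation $B_A$ of the pointed curve $(B,b_1,\ldots,b_\nu)$. On the teeth, the map is $\gamma_i$. On the handle, it is
\[
B_A\xrightarrow{\ \mathrm{Fr}\ }B_A^{(p)}\xrightarrow{\ \theta\ }C\times\Spec A\longrightarrow Y^\circ,
\]
where $\mathrm{Fr}$ is the Frobenius morphism relative to $A$, and $\theta$ is an isomorphism that takes the marked sections to the points $y_i$.

Let $\Phi$ be a formal deformation of $\varphi$ over $k[[t]]$. It is standard modulo $t$. Suppose that it is standard over $A$. We show that it is standard over $A'=k[t]/(t^{m+1})$. Put $\epsilon=t^m$.

\smallskip\noindent\emph{Local comparison with Frobenius.}
At $y_i$, choose formal coordinates $z=(z_1,z_2,z_3)$ in which $C$ is the first axis, the branch of $\Gamma_i$ is the second axis, and $v_i=(0,1,0)$. Over $A$, let $x$ be a parameter on $B_A$ along the $i$-th section, and let $x'=z_2$ on the tooth. Lift them as in \eqref{eq:node}, so that $xx'=\tau_i\epsilon$. Section~\ref{sec:node} gives pointed deformations $B_{A'}$ and $\Gamma_{i,A'}$ of the handle and the teeth.

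Cover $C$ by affine open sets $U_\alpha$ so that each $y_i$ lies in exactly one of them. Over $U_\alpha$, smoothness allows us to lift $\theta$ to an isomorphism
\[
\theta_\alpha:B_{A'}^{(p)}|_{U_\alpha}\longrightarrow U_\alpha\times\Spec A'
\]
that takes the marked sections to the $y_i$. Away from the $b_i$, the maps $\Phi$ and $\theta_\alpha\circ\mathrm{Fr}$ agree modulo $\epsilon$. They therefore differ by $\epsilon\sigma_\alpha$ for a section $\sigma_\alpha$ of $F^*E$. Two lifts of $\theta$ differ by a vector field on $C$, so
\begin{equation}\label{eq:cocycle}
\sigma_\alpha-\sigma_\beta\in T_C(U_\alpha\cap U_\beta).
\end{equation}

If $y_i\in U_\alpha$, then $(\theta_\alpha\circ\mathrm{Fr})^*z_1=h(x^p)$ for a power series $h$ over $A'$ without constant term. At the node we can thus write
\begin{equation}\label{eq:local}
\Phi^*z=\bigl(h(x^p),x',0\bigr)+\epsilon\bigl(a_i(x)+a_i'(x')\bigr),\qquad a_i'(0)=0,
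\end{equation}
where $a_i$ and $a_i'$ are triples of power series over $k$.

\smallskip\noindent\emph{The teeth.}
On the punctured branch of the tooth, we have $x=\tau_i\epsilon/x'$. Hence $x^p=\epsilon x=0$, and \eqref{eq:local} becomes
\[
(0,x',0)+\epsilon\bigl(a_i(0)+a_i'(x')\bigr).
\]
This has no pole. So $\Phi$ extends to a deformation of $\gamma_i$ with domain $\Gamma_{i,A'}$, and this deformation is trivial because $\gamma_i$ is rigid. In particular, the branch still maps into the second axis, and
\begin{equation}\label{eq:value}
a_i(0)\in kv_i .
\end{equation}

\smallskip\noindent\emph{The nodes are not smoothed.}
On the punctured branch of the handle, \eqref{eq:local} gives
\[
\sigma_\alpha=\frac{\tau_iv_i}{x}+a_i(x).
\]
By \eqref{eq:cocycle}, the class of these polar parts in $H^1(F^*E)$ comes from $H^1(T_C)$. Pairing it with $\eta\in H^1(\cN)^*$ gives $\sum_i\tau_i\,\eta(b_i)(v_i)=0$, where $K_B$ is trivialized at $b_i$ by $dx$. By (b), every $\tau_i$ is zero.

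\smallskip\noindent\emph{The handle.}
The $\sigma_\alpha$ are now regular, and by \eqref{eq:cocycle} they define a section of $\cN$. This section is zero by \eqref{eq:value} and (a). In other words, $\sigma_\alpha\in T_C(U_\alpha)$ for all $\alpha$. Its value at $y_i$ is $a_i(0)\in T_{y_i}C\cap kv_i=0$.

Correct each $\theta_\alpha$ by the vector field $\epsilon\sigma_\alpha$. The corrected isomorphisms still take the marked sections to the $y_i$, and now $\Phi=\theta_\alpha\circ\mathrm{Fr}$. They agree on overlaps, because $T_C\to F_*F^*E$ is injective. Also, $a_i(0)=0$ says that the marked section of the $i$-th tooth maps to $y_i$. As $\gamma_i$ is unramified, that section is constant. Thus $\Phi$ is standard over $A'$.

\smallskip\noindent\emph{Conclusion.}
By induction, $\Phi$ is standard to every order. The deformation of the pointed handle is given, in coordinates on its universal deformation space, by power series $f_j\in tk[[t]]$. Its Frobenius twist is given by the $f_j^p$ and is trivial. Since $k[[t]]$ is reduced, all $f_j$ vanish. Finally, $\theta$ is the identity because $H^0(T_C)=0$. Hence $\Phi$ is trivial.
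\end{proof}

\subsection{Choosing the teeth}
\begin{lemma}\label{lem:choice}
Suppose that $N$ is a direct sum of two line bundles of degree $d$. Let $\Sigma\subset C(k)$ have more than $pd+16g$ points. Suppose that at each point of $\Sigma$ we are given five teeth, no three of whose directions are coplanar. Then $\nu$ of these teeth satisfy the hypotheses of Proposition~\ref{prop:isolated}.
\end{lemma}

\begin{proof}
A tooth at $y=F(b)$ with direction $v\notin T_yC$ defines the functional $s\mapsto s^\perp(b)\bmod kv$ on $H^0(\cN)$ and the functional $\eta\mapsto\eta(b)(v)$ on $H^1(\cN)^*$. Suppose that we have chosen fewer than $\nu$ teeth and that both families of functionals are independent. Take nonzero elements $s$ and $\eta$ in their respective common kernels.

By Lemma~\ref{lem:sheaf}, $s^\perp$ is nonzero and so has at most $pd$ zeros, while $\eta$ has at most $4g-4$ zeros. Fewer than $12g$ points have been used. There is therefore an unused point $y=F(b)\in\Sigma$ with $s^\perp(b)\ne0$ and $\eta(b)\ne0$. Each of the two planes
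\[
T_yC+ks^\perp(b),\qquad \ker\eta(b)
\]
in $T_yY^\circ$ contains at most two of the five directions. Choose a tooth whose direction lies in neither. Its two functionals are nonzero on $s$ and $\eta$, respectively, so both families remain independent. After $\nu$ steps, both are bases.
\end{proof}

\section{From isolated combs to curves of logarithmic genus}\label{sec:completion}

\subsection{Choosing the polarization}
Let $Y$ be as in Theorem~\ref{thm:main}. Miyaoka's theorem \cite[Corollary~8.6]{Miy} states that the cotangent sheaf of a normal projective variety that is not uniruled is nef on a general complete-intersection curve cut out by sufficiently large multiples of an ample divisor. A nef bundle of degree zero on a curve is semistable. We can therefore choose a multiple $L$ of $H$ that satisfies \eqref{eq:vanishing} and such that $T_Y|_{C_\ell}$ is semistable for a general line $\ell\subset V$. It suffices to prove the theorem with degrees measured by $L$.

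Take the model over $R$ from Section~\ref{sec:model}. Let $K$ be the fraction field of $R$, and let $e$ be its degree over a purely transcendental subfield over which it is finite. A dense open subset of $\Spec R_{\mathbb Q}$ is then finite and flat of degree $e$ over an open subset of an affine space. Hence every dense open subset of $\Spec R$ has a point over a number field of degree at most $e$. For all large primes $p$, it consequently has a closed point of residue characteristic $p$ whose residue field has at most $p^e$ elements.

With $g=d+1$ and $c_2$ as in Proposition~\ref{prop:teeth}, put
\[
c_3=g+24gec_2,\qquad c=2c_3 .
\]

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
Fix $d_0$. Consider the complete integral curves $D\subset Y^\circ$ that are defined over $\overline K\subset\CC$ and satisfy $L\cdot D\ge d_0$ and $g(D)\le c\log(L\cdot D)$. The closure $Z$ of their union is Galois invariant, hence defined over $K$. Suppose that $Z\ne Y$, and extend $Z$ to $\cY$ by taking its closure.

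Lines with rational coordinates in the basis $(e_i)$ are Zariski dense in the Grassmannian. Choose a transverse one whose curve $C$ meets $U\setminus Z$ and has $T_Y|_C$ semistable. Over a dense open subset of $\Spec R$, these properties hold on all geometric fibers, and the number of points of $C\setminus U$ on a fiber is bounded.

For a large prime $p$, choose a closed point $\mathfrak m$ of this open subset, of residue characteristic $p$, with $|R/\mathfrak m|\le p^e$. Let $\FF_Q$ be the quadratic extension of $R/\mathfrak m$, so that $p^2\le Q\le p^{2e}$. By the Weil bound, the set $\Sigma=(C\cap U)(\FF_Q)$ has at least $Q-2g\sqrt Q-O(1)$ points. For large $p$, this exceeds $pd+16g$.

Proposition~\ref{prop:teeth} provides five teeth at each point of $\Sigma$. By Lemma~\ref{lem:choice} and Proposition~\ref{prop:isolated}, we obtain an isolated comb whose handle $B$ is the Frobenius cover of the reduction $C_{\mathfrak m}$. Its arithmetic genus is at most
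\[
g+12g\,c_2\log Q\le c_3\log p .
\]

By Lemma~\ref{lem:lifting}, the comb is the geometric special fiber of a stable map to $\cY^\circ$ over a discrete valuation ring whose fraction field is finite over $K$. After a finite extension, the components of the generic fiber are geometrically irreducible. Let $D'$ be the component whose closure contains $B$, and let $D\subset Y^\circ$ be its image. Then
\[
\deg L|_{D'}\ge pd,\qquad g(D)\le g(D')\le c_3\log p .
\]

The closure of $D$ contains $C_{\mathfrak m}$, so $D\not\subset Z$. For the same reason, the stable reduction of the normalization map of $D$ has a component that dominates $C_{\mathfrak m}$. Hence $g(D)\ge g\ge2$. By Riemann--Hurwitz, $D'\to D$ has degree at most $c_3\log p$. For large $p$, we conclude that
\[
L\cdot D\ge\frac{pd}{c_3\log p}\ge\max(\sqrt p,d_0),\qquad g(D)\le c\log(L\cdot D).
\]
By the definition of $Z$, this forces $D\subset Z$, a contradiction. \qed

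\begin{remark}
The Frobenius morphism itself does not lift, since $C$ has genus at least $2$. The lift of the comb leaves $C$, and its large component is a new curve that specializes to $C_{\mathfrak m}$ with high multiplicity. The argument uses dimension three in Lemmas~\ref{lem:lifting}, \ref{lem:gluing} and~\ref{lem:sheaf}(2). On a Calabi--Yau $n$-fold, the expected dimension is $(n-3)(1-g)$, which is negative for $n>3$ and $g\ge2$.
\end{remark}

\part{General case}\label{part:general}

\section{Overview: general case}
This part proves Theorem~\ref{thm:orbifold} and the following extension of the first assertion of Theorem~\ref{thm:main_gen}.

\begin{theorem}\label{thm:kodaira}
Let $X$ be a smooth projective variety of positive dimension that is not of general type. If $\dim X\le3$ or $\kappa(X)\ge\dim X-3$, then $X$ has dense curves of logarithmic genus.
\end{theorem}

\subsection{Proof strategy}
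A klt Calabi--Yau orbifold has a Gorenstein index-one cover. If the cover has irregularity zero, Theorem~\ref{thm:main} applies. Otherwise it splits off an abelian variety after an \'etale cover, and isogenies give the curves. Theorem~\ref{thm:kodaira} then follows from the Iitaka fibration and minimal model theory in dimension at most three.

\section{Descending curves of logarithmic genus}

\subsection{Covers, fibrations and abelian factors}
\begin{lemma}\label{lem:descent}
A projective variety $X$ has dense curves of logarithmic genus in each of the following cases.
\begin{enumerate}
\item There is a dominant generically finite rational map $X'\dashrightarrow X$ from a projective variety with this property.
\item There is a surjective morphism $X\to T$ whose very general fiber is a variety with this property.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), resolve the graph to obtain $\rho:W\to X'$ and $\pi:W\to X$. Let $H'$ be ample on $X'$. Since $\pi^*H$ is big, $m\pi^*H-\rho^*H'$ is linearly equivalent to an effective divisor for some $m>0$. A curve on $X'$ that is not contained in a suitable proper closed subset lifts to $W$ and meets the complement of this divisor and of $\pi^{-1}(Z)$. Its $H$-degree is at least $1/m$ times its $H'$-degree. For large degrees, doubling $c$ absorbs this factor.

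For (2), polarize the fibers by $H$ and take their constants $c$ to be integers. Since $\CC$ is uncountable, one value of $c$ works for a Zariski dense set of fibers. One of these fibers is not contained in $Z$.
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $\mathsf A$ be an abelian variety of positive dimension and $W$ a projective variety. Every open subset of $\mathsf A\times W$ with complement of codimension at least $2$ has dense curves of logarithmic genus.
\end{lemma}

\begin{proof}
Fix $f:C\to\mathsf A$. For $m\ge1$ and $(a,w)\in\mathsf A\times W$, the map $x\mapsto(mf(x)+a,w)$ has fixed genus and degree proportional to $m^2$. The evaluation $C\times\mathsf A\times W\to\mathsf A\times W$ is smooth. Hence, for general $(a,w)$, the curve is not contained in $Z$ and misses a given closed subset of codimension at least $2$.
\end{proof}

\subsection{Calabi--Yau orbifolds}
\begin{proof}[Proof of Theorem~\ref{thm:orbifold}]
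By \cite[Theorem~4.2]{Amb}, we have $K_X+\Delta\sim_{\mathbb Q}0$. Let $\pi:Y\to X$ be the index-one cover, see \cite[Section~2.3]{Kol2}. It has ramification index $m_i$ over $D_i$, has no other ramification in codimension one, and satisfies $K_Y=\pi^*(K_X+\Delta)\sim0$. By \cite[Proposition~5.20]{KM}, $Y$ is klt. As $K_Y$ is Cartier, $Y$ is canonical. Put $Y^\circ=Y_{\mathrm{reg}}\cap\pi^{-1}(X^\circ)$. Its complement has codimension at least $2$.

If $H^1(\OO_Y)=0$, then $Y^\circ$ has dense curves of logarithmic genus by Theorem~\ref{thm:main}. Otherwise, by \cite[Theorem~8.3]{Kaw}, $Y$ has a finite \'etale cover $\mathsf A\times W$ with $\mathsf A$ an abelian variety of positive dimension. Lemma~\ref{lem:abelian} then gives the same conclusion.

Polarize $Y$ by $\pi^*H$, choose the curves so that they are not contained in $\pi^{-1}(Z\cup\bigcup D_i)$, and compose them with $\pi$. This gives \eqref{eq:loggenus}. On $Y^\circ$, the divisor $\pi^*D_i$ is $m_i$ times a Cartier divisor, which proves the assertion on contact orders.
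\end{proof}

\subsection{Varieties not of general type}
\begin{proof}[Proof of Theorem~\ref{thm:kodaira}]
We use the minimal model program and abundance in dimension at most three \cite{Flips}. In these dimensions, a variety with $\kappa=-\infty$ is uniruled, and a variety with $\kappa=0$ is birational to a terminal projective variety with $K\sim_{\mathbb Q}0$.

If $X$ is covered by curves of geometric genus $0$ or $1$, we compose their normalizations with self-maps of large degree. This settles the uniruled case. It also settles elliptic curves, and K3 surfaces, which are covered by curves of genus $1$ \cite{MM}.

A surface with $\kappa=0$ is dominated by a K3 surface or an abelian surface, so Lemmas~\ref{lem:descent}(1) and~\ref{lem:abelian} apply. For a threefold with $\kappa=0$, apply Theorem~\ref{thm:orbifold} to a minimal model with $\Delta=0$, and then use Lemma~\ref{lem:descent}(1).

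In the remaining cases, a birational model of $X$ carries an Iitaka fibration whose very general fiber has Kodaira dimension zero and dimension $1$, $2$ or $3$. Lemma~\ref{lem:descent} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main_gen}]
The first assertion is contained in Theorem~\ref{thm:kodaira}. By Lemma~\ref{lem:descent}(1), it extends to singular threefolds. For large $d_0$, the inequalities \eqref{eq:hyperbolic} and \eqref{eq:loggenus} are incompatible. So a pseudo-algebraically hyperbolic threefold is of general type.

Suppose finally that $X$ is smooth and algebraically hyperbolic. Then $K_X$ is big, and we can write $K_X\sim_{\mathbb Q}A+E$ with $A$ ample and $E$ effective. For small rational $t>0$, the pair $(X,tE)$ is klt. Since $X$ contains no rational curve, the cone theorem \cite[Theorem~3.7]{KM} shows that $K_X+tE$ is nef. Hence $(1+t)K_X\sim_{\mathbb Q}(K_X+tE)+tA$ is ample.
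\end{proof}

\end{document}
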